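\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Val}{Val}

\title[Weak approximation and Kodaira dimension]{Weak approximation on varieties of arbitrary Kodaira dimension}
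\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\kappa\geq 0$, we construct a smooth projective variety over $\bbQ$ of Kodaira dimension $\kappa$ that satisfies weak approximation over every number field. Its dimension exceeds $\kappa$ by an absolute constant. The construction rests on a description of the closure of the rational points on Calabi--Yau varieties defined by a trace and a norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth, projective, geometrically integral variety over a number field $K$. We say that $V$ satisfies \emph{weak approximation} over $K$ if $V(K)$ is non-empty and dense in $V(\bbA_K)=\prod_v V(K_v)$. A rational variety has this property over every finite extension of $K$. Conversely, having it over every finite extension restricts the geometry of $V$, since both \'etale covers and Brauer classes can obstruct approximation. Harari~\cite{Harari} showed that $V$ must be geometrically simply connected, whence $\mathrm{H}^1(V,\cO_V)=0$.

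In 2010, Wittenberg asked whether such a variety must be rationally connected, or at least satisfy $\mathrm{H}^i(V,\cO_V)=0$ for all $i>0$, see~\cite[\S1]{BN}. The answer for $i=2$ is yes. This was proved by Bright and Newton~\cite{BN} in the presence of a prime of good ordinary reduction, and by Ambrosi, Newton and Pagano~\cite{ANP} in general. Positive approximation results for varieties that are not uniruled have centred on K3 surfaces. Swinnerton-Dyer~\cite{SD}, Pannekoek~\cite{Pannekoek} and Konstantinou, Navone and Spencer~\cite{KNS} proved $p$-adic density of the rational points on certain quartic and Kummer surfaces, with~\cite{KNS} reaching simultaneous density at an infinite set of primes. Corvaja and Zannier~\cite{CZ} proved the Hilbert property, which weak approximation would imply, for the Fermat quartic. All of these surfaces have Kodaira dimension zero.

In this paper, we show that weak approximation at all places, and over all number fields, is compatible with every Kodaira dimension.

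\begin{theorem}\label{thm:kodaira}
There is an absolute constant $c$ with the following property. For all integers $\kappa\geq 0$ and $N\geq \kappa+c$, there is a smooth, projective, geometrically integral variety $V/\bbQ$, of dimension $N$ and Kodaira dimension $\kappa$, that satisfies weak approximation over every number field. It has $\mathrm{H}^N(V,\cO_V)\neq 0$. If $\kappa\geq 1$ then, for fixed $\kappa$ and $N$, the dimension of $\mathrm{H}^N(V,\cO_V)$ can be made arbitrarily large.
\end{theorem}

\begin{remark}
In particular, both of the questions above have negative answers. The Bombieri--Lang conjecture predicts that $\kappa<N$ for any positive-dimensional variety with dense rational points, so the range in Theorem~\ref{thm:kodaira} should be optimal apart from the value of $c$. Our constant is very large.
\end{remark}

The varieties in Theorem~\ref{thm:kodaira} are fibred in varieties of the following kind. Let $L/K$ be a finite Galois extension, let $m\geq 4$, put $n=m[L:K]$ and let $\psi\in K\setminus\{0,n^n\}$. Define $X=X(L/K,m,\psi)\subset \Res_{L/K}\bbG_{\mathrm m}^m$ by
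\begin{equation}\label{eq:X}
\Tr_{L/K}(x_1+\dots+x_m)=1,\qquad \Nm_{L/K}(x_1\cdots x_m)=\psi^{-1}.
\end{equation}
Geometrically, $X$ is birational to a member of the mirror Dwork family of Calabi--Yau varieties of dimension $n-2$. Let $T\subset\Res_{L/K}\bbG_{\mathrm m}$ be given by $\Nm_{L/K}(z)=\psi^{-1}$ and let $\pi:X\to T$ be the product of the coordinates. Let $S_\psi$ be the finite set consisting of the finite places $v$ of $K$ with $|\psi-n^n|_v<1$ and the real places at which $\psi>n^n$. Note that $S_\psi$ is empty, whatever the field $K$, if $\psi=n^n-1$.

\begin{theorem}\label{thm:closure}
There is an absolute constant $m_0$ such that the following holds for all $L/K$, all $m\geq m_0$ and all $\psi$ as above. Let $S$ be a finite set of places of $K$ disjoint from $S_\psi$. Then the closure of $X(K)$ in $\prod_{v\in S}X(K_v)$ is the inverse image under $\pi$ of the closure of $T(K)$ in $\prod_{v\in S}T(K_v)$.
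\end{theorem}

\begin{corollary}\label{cor:BM}
Suppose that $m\geq m_0$ and $S_\psi=\emptyset$. Then the rational points of any smooth projective compactification of $X$ are dense in its Brauer--Manin set.
\end{corollary}

When $L=K$, the variety $T$ is a point and we obtain a very explicit statement.

\begin{corollary}\label{cor:split}
For $n\geq m_0$, every smooth projective model of the hypersurface
\[(x_1+\dots+x_n)^n=(n^n-1)\,x_1\cdots x_n\]
in $\bbP^{n-1}_\bbQ$ satisfies weak approximation over every number field.
\end{corollary}

The locus $x_1+x_2=0$ in $X$ is rational over $T$. We prove Theorem~\ref{thm:closure} by moving a point of any given open set of local points into this locus, using birational automorphisms that exchange the sums of two groups of coordinates. The first difficulty is that the orbits of these automorphisms modulo a prime might be small. We rule this out, uniformly over all finite fields, by playing the sum-product theorem against a count of torsion points on a pencil of elliptic curves. The second difficulty is that a fixed number of coordinates must serve for arbitrarily many places, of arbitrarily large local degree. For this we use the fact that, once two coordinates have a very large sum, the automorphisms approximate monomial transformations of the others.

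\begin{remark}
\begin{enumerate}
\item Propagating rational points along several elliptic fibrations is also the method of~\cite{SD} and~\cite{CZ}. The idea of enlarging an orbit over a finite field by passing to points of ever larger order is due to Bourgain, Gamburd and Sarnak~\cite{BGS}, in their work on Markoff triples.
\item Parametric families of rational numbers with prescribed sum and product were found by Ulas~\cite{Ulas}. Our parametrisation~\eqref{eq:param} is of the same kind.
\end{enumerate}
\end{remark}

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} introduces the automorphisms and the associated elliptic curves. In Section~\ref{sec:finite} we show that, over a finite field, the orbit of any sufficiently long non-constant tuple contains a tuple with a vanishing subsum. In Section~\ref{sec:one} we deduce that orbits are unbounded at any one place. Section~\ref{sec:mult} treats the monomial transformations. In Section~\ref{sec:several} we pass to several places and prove Theorem~\ref{thm:closure} and its corollaries. Theorem~\ref{thm:kodaira} is proved in Section~\ref{sec:kodaira}.

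\subsection{Notation}
For a finite set $S$ of places of $K$, we write $K_S=\prod_{v\in S}K_v$, and similarly for $L$. Absolute values are normalised to satisfy the triangle inequality, and $\|\cdot\|$ denotes the maximum over the places and coordinates under consideration.

A \emph{block} is a finite set of indices. For a tuple $x$ and a block $I$, we write $x_I=(x_i)_{i\in I}$ and $s_I=\sum_{i\in I}x_i$. For non-empty $I$, we call $s_I$ a \emph{subsum} of $x$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Trace--norm varieties}\label{sec:geometry}

Over $L$, the variety $X$ becomes
\[W:\quad y_1+\dots+y_n=1,\qquad y_1\cdots y_n=\psi^{-1},\]
where the $y_j$ are the conjugates of the $x_i$. Since $\psi\neq n^n$, it is smooth. Its projection to any $n-2$ coordinates is dominant. Over $\bbC$, let $D\subset\bbP^{n-1}$ be the smooth hypersurface $\sum z_j^n=\psi^{1/n}\prod z_j$. Setting $y_j=z_j^n/\sum_i z_i^n$ identifies $W$ with the quotient of $D\cap\{\prod z_j\neq0\}$ by $\{\zeta\in\mu_n^n\mid\prod\zeta_j=1\}$. In particular, $X$ is geometrically integral. This group preserves the residue form that trivialises the canonical bundle of $D$. That form therefore descends to a square-integrable $(n-2)$-form $\omega$ on $W$, on which a permutation of the $y_j$ acts by its sign.

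Fix a finite set $S$ of places of $K$, and let $\Sigma$ be the set of places of $L$ above $S$. Thus $X(K_S)$ consists of the $x\in(L_\Sigma^\times)^m$ satisfying~\eqref{eq:X}. Let $\overline{T(K)}$ be the closure of $T(K)$ in $T(K_S)$.

\begin{lemma}\label{lem:T}
The set $\overline{T(K)}$ is open. It is stable under multiplication by $\gamma(z)/z$ for all $z\in L_\Sigma^\times$ and $\gamma\in\Gal(L/K)$.
\end{lemma}

\begin{proof}
The second statement holds because $L^\times$ is dense in $L_\Sigma^\times$. It implies the first, since $(z_\gamma)_\gamma\mapsto\prod_\gamma\gamma(z_\gamma)/z_\gamma$ is a smooth homomorphism onto the norm one torus, and so has open image on $K_S$-points.
\end{proof}

\begin{lemma}\label{lem:Z}
If $T(K)\neq\emptyset$ then $X(K)\neq\emptyset$. If $x\in X(K_S)$ satisfies $x_1+x_2=0$, $x_3+x_4\in L_\Sigma^\times$ and $\pi(x)\in\overline{T(K)}$, then $x$ lies in the closure of $X(K)$.
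\end{lemma}

\begin{proof}
Let $z=\pi(x)$, $s=\sum x_i$ and $u=x_1x_3$. Then
\begin{equation}\label{eq:param}
\frac{x_4}{x_3}=\frac{-z}{u^2x_5\cdots x_m},\qquad x_3+x_4=s-\sum_{i\geq5}x_i,\qquad x_1=-x_2=\frac{u}{x_3}.
\end{equation}
These formulae express $x$ as a rational function of $z,s,u,x_5,\dots,x_m$, regular at the given values. They define a point of $X$ whenever they make sense, $z$ lies in $T$ and $s$ has trace $1$. Approximating the parameters by global ones proves the second statement, and choosing any sufficiently general global parameters proves the first.
\end{proof}

\subsection{Exchanges}

\begin{definition}
Let $I$ and $J$ be disjoint non-empty blocks of the same size. The \emph{exchange} of $I$ and $J$ multiplies $x_I$ by $s_J/s_I$, multiplies $x_J$ by $s_I/s_J$, and fixes the other coordinates. It is \emph{defined} at a tuple of units if $s_I$ and $s_J$ are invertible. A \emph{word} in a block $A$ is a sequence of exchanges with $I,J\subset A$. The \emph{$A$-orbit} of $x$ is the set of its images under those words in $A$ that are defined at every step. We omit $A$ when it is the whole index set.
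\end{definition}

An exchange is an involution, and it preserves the sum and the product of the coordinates. Exchanges of singletons are transpositions, so every permutation is a word. Exchanging two pairs and then transposing them \emph{swaps their ratios}: each pair keeps its sum and acquires the ratio of the other.

Exchanges are birational automorphisms of $X$. So are the \emph{conjugations}, which apply an element of $\Gal(L/K)$ to a single coordinate. Where they are defined, these maps are local homeomorphisms of $X(K_S)$ preserving $X(K)$. By Lemma~\ref{lem:T}, they also preserve $\pi^{-1}(\overline{T(K)})$.

\subsection{Elliptic curves}

Let $F$ be a field and let $(a,b,c,d)\in(F^\times)^4$. Put $s=a+b+c+d$, $\varepsilon=ad$ and $\varepsilon'=bc$, and consider
\[E:\quad \eta^2-s\xi\eta=\xi(\xi-\varepsilon)(\xi-\varepsilon').\]
Its discriminant is $\Delta=(\varepsilon\varepsilon')^2\bigl((s^2-4\varepsilon-4\varepsilon')^2-64\varepsilon\varepsilon'\bigr)$. Let
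\[P=(-ac,\,-ac(a+b)),\qquad Q=(\varepsilon',0).\]
Let $\tau$ be the word that transposes the two middle coordinates and then exchanges the first two with the last two.

\begin{lemma}\label{lem:translate}
Suppose that $\Delta\neq0$ and that $\tau$ is defined at $(a,b,c,d)$. Then $P$ and $Q$ lie on $E$, and $\tau$ fixes $E$ and $Q$ and replaces $P$ by $P+Q$.
\end{lemma}

\begin{proof}
Both steps of $\tau$ preserve $s$, $\varepsilon$ and $\varepsilon'$. On the line $\eta=a(\xi-\varepsilon')$, the equation of $E$ becomes
\[(\xi-\varepsilon')(\xi+ac)(\xi+ab)=0.\]
The three intersection points are $Q$, $P$ and the point obtained from $P$ by transposing $b$ and $c$. So the transposition sends $P$ to $-P-Q$. The exchange fixes $ac$ and replaces $a+b$ by $s-a-b$. It therefore sends $(\xi,\eta)$ to $(\xi,s\xi-\eta)$, which is negation on $E$.
\end{proof}

For fixed $s,\varepsilon,\varepsilon'$, the four coordinates are rational functions of $P$, namely $a=\eta/(\xi-\varepsilon')$, $c=-\xi/a$, $b=\varepsilon'/c$ and $d=\varepsilon/a$.

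\begin{lemma}\label{lem:torsion}
Let $F$ be any field and fix $b,c,d\in F^\times$ with $(b+d)(c+d)\neq0$. If $a$ is an indeterminate, then $Q$ has infinite order. For each integer $N\geq1$, all but at most $15N^3$ values $a\in F$ give a smooth curve on which $Q$ has order greater than $2N$.
\end{lemma}

\begin{proof}
We may assume that $F$ is algebraically closed. The Weierstrass coefficient of weight $i$ has degree at most $i$ in $a$. In every characteristic, $\Delta$ has degree $6$ and the invariant $c_4$ has degree $4$. Hence the equation is minimal at all finite places and defines a rational elliptic surface with a fibre of type $\mathrm{I}_6$ at infinity.

The point $Q$ is singular on a finite fibre only if $s=0$ and $ad=bc$. These equations imply $(b+d)(c+d)=0$, so $Q$ meets the identity component of every finite fibre. Suppose that it meets the $i$th component at infinity. Shioda's height formula~\cite[Theorem~8.6]{Shioda} reads
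\[\langle Q,Q\rangle=2+2(Q\cdot O)-\frac{i(6-i)}{6}\geq\frac12.\]
Thus $Q$ has infinite order, and the $k$th division polynomial evaluated at $Q$ is a non-zero element of $F[a]$. It has degree at most $k^2-1$, because the division polynomial is isobaric of that weight. The number of values of $a$ to be excluded is therefore at most $6+\sum_{k\leq 2N}(k^2-1)\leq15N^3$.
\end{proof}

\section{Finite fields: vanishing subsums}\label{sec:finite}

Throughout this section, $F$ is a finite field. We call a tuple of elements of $F^\times$ \emph{free} if no tuple in its orbit has a vanishing subsum. Every word is defined at a free tuple. Our aim is the following result.

\begin{proposition}\label{prop:finite}
There is an absolute constant $m_1$ such that every free tuple of length at least $m_1$ has all of its coordinates equal.
\end{proposition}

We use three results from additive combinatorics. The first is Pl\"unnecke's inequality~\cite[\S6.5]{TV}: if $R,R'$ are finite non-empty subsets of an abelian group and $|R+R'|\leq\lambda|R'|$, then $|R+R|\leq\lambda^2|R'|$. The second is the sum-product theorem of Bourgain, Katz and Tao~\cite{BKT}, in the following form.

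\begin{theorem}[{\cite[Theorem~2.55]{TV}}]\label{thm:BKT}
There is an absolute constant $C_0\geq1$ with the following property. Let $R\subset F$ be non-empty, let $\lambda\geq2$ and suppose that $|R+R|$ and $|R\cdot R|$ are at most $\lambda|R|$. Then either $|R|\leq\lambda^{C_0}$, or there are a subfield $F_0$ and $\theta\in F^\times$ with $|F_0|\leq\lambda^{C_0}|R|$ and $|R\setminus\theta F_0|\leq\lambda^{C_0}$.
\end{theorem}

The third goes back to S\'ark\"ozy~\cite{Sarkozy}.

\begin{lemma}\label{lem:Sarkozy}
Let $U_1,\dots,U_4$ be subsets of a field with $q$ elements. If $\prod|U_i|>q^3$ then $u_1u_2+u_3+u_4=0$ for some $u_i\in U_i$.
\end{lemma}

\begin{proof}
For a non-trivial additive character $\chi$, the Cauchy--Schwarz inequality gives $|\sum\chi(u_1u_2)|\leq(q|U_1||U_2|)^{1/2}$. By Parseval's identity for $U_3$ and $U_4$, the number of solutions differs from $q^{-1}\prod|U_i|$ by at most $(q\prod|U_i|)^{1/2}$.
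\end{proof}

Given a free tuple and a block $A$, let $\Val(A)$ be the set of values taken on the $A$-orbit by a coordinate with index in $A$. This does not depend on the index, since permutations are words. Words in disjoint blocks can be applied independently of one another.

\begin{lemma}\label{lem:growth}
There are absolute constants $\epsilon>0$ and $N_0$ with the following property. Let $x$ be free and let $A_1,\dots,A_5$ be disjoint blocks with $|\Val(A_i)|\geq N\geq N_0$. Let $A$ consist of these blocks and $17$ further indices. Then $|\Val(A)|\geq N^{1+\epsilon}$.
\end{lemma}

\begin{proof}
Take $\epsilon=1/(20C_0)$. We may assume that $N$ is a large integer. Suppose that $|\Val(A)|<N^{1+\epsilon}$.

Attach three of the further coordinates, say $b,b',b''$, to $A_i$ and put $\sigma_i=b'+b''$. Give a coordinate of $A_i$ the value $a\in\Val(A_i)$ and exchange $(a,b)$ with $(b',b'')$. The first pair becomes $(r,\sigma_i-r)$, where $r=\sigma_ia/(a+b)$ is an injective function of $a$. We thus obtain sets $R_1,\dots,R_5$ of size $N$, and five disjoint pairs of coordinates, such that the $i$th pair can independently be given any value $(r,\sigma_i-r)$ with $r\in R_i$. Two coordinates of $A$ have not been used; call their values $e,e'$.

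Let $R$ be $R_i$ or $\sigma_i-R_i$, and let $j\neq i$. For $r\in R$ and $r'\in R_j$, exchanging $(r,r')$ with $(e,e')$ produces the value $e(r+r')/(e+e')$. Exchanging the $i$th pair with $(r',e)$ instead produces the value $r(r'+e)/\sigma_i$. Hence
\begin{equation}\label{eq:small}
|R+R_j|<N^{1+\epsilon},\qquad |R\cdot(R_j+e)|<N^{1+\epsilon}.
\end{equation}
By freeness, $R$ and $R_j+e$ lie in $F^\times$. Pl\"unnecke's inequality in $F$ and in $F^\times$ shows that $|R+R|$ and $|R\cdot R|$ are at most $N^{1+2\epsilon}$. By Theorem~\ref{thm:BKT}, more than $2N/3$ elements of $R$ lie in a set $\ell(R)=\theta F_0$, where $F_0$ is a subfield with at most $N^{1.1}$ elements.

Suppose that $\ell(R)\neq\ell(R_j)$. Their intersection is either $\{0\}$ or a dilate of a proper subfield of one of the two fields involved, so it has at most $N^{0.55}$ elements. Then $|R+R_j|\geq\frac49N^{1.45}$, contrary to~\eqref{eq:small}. Therefore $R_1,\dots,R_5$ and $\sigma_1-R_1$ all give the same set $\ell$. There is an $r\in R_1$ such that $r$ and $\sigma_1-r$ both lie in $\ell$, and hence $\ell=\sigma_1F_0$.

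Fix $r_5\in R_5\cap\ell$. Apply Lemma~\ref{lem:Sarkozy} in $F_0$ to the sets obtained from $R_1$, $R_2+r_5$, $R_3$ and $R_4$ by intersecting with $\ell$ and dividing by $\sigma_1$. This is allowed because $(2N/3)^4>N^{3.3}$. We obtain $r_i\in R_i$ with
\[\frac{r_1(r_2+r_5)}{\sigma_1}+r_3+r_4=0.\]
Exchanging the first pair with $(r_2,r_5)$ now creates a vanishing subsum, a contradiction.
\end{proof}

The next lemma recovers many small blocks from one large set of values. The important feature is that the exponent $3$ does not depend on $r$.

\begin{lemma}\label{lem:spread}
Let $x$ be free and let $r,N\geq1$ be integers. Suppose that $|\Val(A)|>15rN^3$ and that at least $5r$ indices lie outside $A$. Then some tuple in the orbit of $x$ has $r$ disjoint blocks of size $4$, each with more than $N$ values.
\end{lemma}

\begin{proof}
Outside $A$, choose disjoint blocks $I$ and $J$ of sizes $r-1$ and $r$, and three more indices for each $j\in J$. Give a coordinate $x_i$ with $i\in A$ the value $z\in\Val(A)$, and exchange $I\cup\{i\}$ with $J$. For $j\in J$, the $j$th coordinate becomes $a_j=x_j(z+s_I)/s_J$, an injective function of $z$. The three coordinates $b_j,c_j,d_j$ attached to $j$ do not depend on $z$, and they satisfy the hypothesis of Lemma~\ref{lem:torsion} by freeness.

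We can therefore choose $z$ so that, for all $j\in J$, the curve attached to $(a_j,b_j,c_j,d_j)$ is smooth and $Q$ has order greater than $2N$. By Lemma~\ref{lem:translate}, the powers of $\tau$ produce more than $2N$ quadruples from this one. At most two of them share a first coordinate, since $a$ determines $d$, $b+c$ and $bc$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Choose $l$ with $(1+\epsilon)^l\geq4$, put $r=5^l$, and fix an integer $N_1\geq\max(N_0,16r)$. Applying Lemma~\ref{lem:growth} through $l$ levels, we find an absolute constant $k$ such that any $r$ disjoint blocks of size $4$, each with at least $N\geq N_0$ values, lie in a block of size $k$ with at least $N^4$ values. Put $N_2=N_1^4$, enlarge $k$ so that $k>2N_2$, and let $m_1=2N_2^2+k+5r$.

Suppose that $x$ is free, non-constant and of length at least $m_1$. We claim that some block of size $k$ has at least $N_2$ values. This is clear if $x$ has $N_2$ distinct coordinates. Otherwise, some value $u$ occurs at least $2N_2$ times, and freeness implies that the characteristic of $F$ exceeds $2N_2$. Let $u'\neq u$ be another coordinate. For $1\leq j\leq N_2$, exchanging the $j$-tuples $(u',u,\dots,u)$ and $(u,\dots,u)$ produces the value $u+(u'-u)/j$. These values are distinct, which proves the claim.

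Now suppose that some tuple in the orbit has a block of size $k$ with at least $N^4$ values, where $N\geq N_1$. As $N^4>15rN^3$, Lemma~\ref{lem:spread} and the choice of $k$ give the same statement for $N+1$. So it holds for all $N\geq N_1$, which is absurd because $F$ is finite.
\end{proof}

\section{One place: unbounded orbits}\label{sec:one}

\subsection{General points}

For $k\geq1$, define a rational function of $y=(y_1,\dots,y_5)$ by
\[f_k(y)=\frac{y_1(y_3/y_4)^k+y_2}{y_3+y_4}.\]

\begin{lemma}\label{lem:meagre}
There is a meagre set $\cN\subset(L_\Sigma^\times)^5$ such that every $y\notin\cN$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{dense} At each complex place in $\Sigma$, the point $Q$ attached to $(y_1,\dots,y_4)$ generates a dense subgroup of $E(\bbC)$.
\item\label{open} The $f_k(y)$ generate a subgroup of $L_\Sigma^\times$ whose closure is open.
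\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{dense}, work on the universal cover of the connected manifold $\{\Delta\neq0\}\subset(\bbC^\times)^4$. Write an elliptic logarithm of $Q$ as $\beta_1\omega_1+\beta_2\omega_2$, where $\omega_1,\omega_2$ is a basis of periods and the $\beta_i$ are real-valued and real analytic. If $\bbZ Q$ is not dense at some point, then $k_1\beta_1+k_2\beta_2=k_0$ there, for some coprime integers $k_1,k_2$ and some $k_0\in\bbQ$. Each of these countably many relations holds either on a nowhere dense set or identically. In the latter case, we may change basis so that $\beta_2$ is constant. Then $\beta_1$ is holomorphic and real, so also constant. This is impossible, since $Q$ has order $2$ when $s=0$ and has infinite order at a generic point, by Lemma~\ref{lem:torsion}.

For~\ref{open}, discard the meagre set where, at some place, $y_3/y_4$ is a root of unity or some $f_k$ is zero or undefined. It suffices to work in a small neighbourhood $U$ of one of the remaining points. Put $g=[L:\bbQ]$. We can choose monomials $u_0,\dots,u_g$ in the $f_k$, with linearly independent exponent vectors, which on $U$ are positive at the real places and congruent to $1$ modulo $2p$ at the places of each residue characteristic $p$. Let $\ell_i=\log u_i:U\to L_\Sigma$, with a continuous choice of branch at the complex places.

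Let $p\leq\infty$ lie below $\Sigma$. Let $R_p$ be the product of the $L_w$ for $w\in\Sigma$ above $p$, and let $e\leq g$ be its dimension over $\bbQ_p$. Take $e$ combinations $\ell'_1,\dots,\ell'_e$ of the $\ell_i$ with linearly independent integer coefficient vectors. We claim that the determinant of their images in $R_p$ vanishes on no non-empty open subset of $U$. Up to a non-zero constant, this determinant is $\det(\iota\ell'_i)$, where $\iota$ runs over the $e$ algebra homomorphisms $R_p\to\overline{\bbQ}_p$. Replace $y_2$ by $y_2+z$ with $z\in R_p$ small. The column indexed by $\iota$ consists of $e$ power series in $\iota z$. They are linearly independent, because their derivatives are independent combinations of the functions
\[\frac{1}{\iota z+\iota\bigl(y_2+y_1(y_3/y_4)^k\bigr)},\]
whose poles are distinct. Hence the determinant is a non-zero power series in the variables $\iota z$. These are independent linear forms on $R_p$, so the claim follows.

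Outside a meagre set, then, all of these determinants are non-zero. For finite $p$, it follows that the $\ell_i$ span an open $\bbZ_p$-submodule $M_p$ of $R_p$. For $p=\infty$, it follows that they generate a dense subgroup of $R_\infty$. Indeed, otherwise a non-zero real linear form would take integer values on the $\ell_i$, and so would vanish on $g$ independent integer combinations of them. Subgroups of finite index are then dense in $R_\infty$ too. By the Chinese remainder theorem, the closure of $\sum\bbZ\ell_i$ in $L_\Sigma$ is $R_\infty\times\prod_pM_p$. Exponentiating proves~\ref{open}.
\end{proof}

\begin{definition}
A tuple of elements of $L_\Sigma^\times$ is \emph{general} if its coordinates are algebraically independent over $\bbQ$ at each $w\in\Sigma$, and no five coordinates of a tuple in its orbit form a point of $\cN$. A point $x\in X(K_S)$ is \emph{general} if every sequence of exchanges and conjugations is defined at $x$, and any $m-2$ coordinates of any resulting point form a general tuple.
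\end{definition}

A dominant rational map of smooth geometrically integral $K$-varieties is defined and open on a dense open set of $K_S$-points, so inverse images of meagre sets are meagre. There are countably many conditions to impose. By Baire's theorem, general tuples are dense among all tuples and general points are dense in $X(K_S)$.

\subsection{Separated pairs}

\begin{definition}
Two elements $y,z\in L_w^\times$ are \emph{separated} if $w$ is finite and $|y/z-1|_w\geq1$, or $w$ is real and $yz<0$, or $w$ is complex. Given a tuple and $\Sigma'\subset\Sigma$, a block $A$ is \emph{unbounded at $\Sigma'$} if, for every $M$, some tuple in the $A$-orbit has a coordinate $x_i$ with $i\in A$ and $|x_i|_w>M$ for all $w\in\Sigma'$.
\end{definition}

Unless $w$ is complex, not being separated is an equivalence relation. Put $m_2=2m_1+3$.

\begin{proposition}\label{prop:one}
Let $A$ be a block of size $m_2$ in a general tuple. If two of its coordinates are separated at $w\in\Sigma$, then $A$ is unbounded at $w$.
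\end{proposition}

\begin{proof}
First let $w$ be archimedean. Choose four coordinates $(a,b,c,d)$ in $A$ with $a,d$ separated. If $w$ is complex, then the points $P+kQ$ are dense in $E(\bbC)$, so the non-constant function $b$ is unbounded on them. We conclude by Lemma~\ref{lem:translate}. If $w$ is real, then $Q$ has infinite order, so the closure of these points contains the connected component of $P$ in $E(\bbR)$. Since $\varepsilon<0$, the map $a\mapsto a+\varepsilon/a$ is a homeomorphism from each half-line onto $\bbR$. We can therefore let $b$ tend to infinity while solving $a+\varepsilon/a+b+\varepsilon'/b=s$ continuously for $a$. Thus $b$ is unbounded on the component of $P$, as required.

Now let $w$ be finite, consider only the coordinates in $A$, and suppose that they are bounded on the orbit. Their product is fixed, so they take finitely many absolute values. Let $M$ be the largest, and call a coordinate \emph{large} if it has absolute value $M$. Among the tuples in the orbit with a large coordinate, choose one whose smallest coordinate $d$ is as small as possible.

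At most two of its coordinates fail to be large. Otherwise, let $a,b,d$ be three such coordinates, let $c$ be large, and exchange $(a,b)$ with $(c,d)$. The first pair then has a sum of absolute value $M$, so contains a large coordinate. But $d$ is multiplied by $(a+b)/(c+d)$ and becomes smaller, a contradiction.

Next, we arrange that two of the large coordinates are separated. If all coordinates are large then, by invariance of the product, the same holds for the original tuple, and we use that one. Otherwise $|d|_w<M$. Suppose that no two large coordinates are separated, take three of them, $a,b,c$, and exchange $(a,b)$ with $(c,d)$. Maximality of $M$ forces $|a+b|_w=M$. So the large coordinates stay large, and $c$ is multiplied by a unit congruent to $2$. It is now separated from any large coordinate that was not involved.

Divide the large coordinates by one of them and reduce modulo $w$. This gives a non-constant tuple of length at least $2m_1+1$. Apply Proposition~\ref{prop:finite} to $m_1$ of its coordinates, not all equal. We find a word, defined on the reduction, that creates a vanishing subsum with $k\leq m_1$ terms. Apply this word to our tuple. The reduction remains non-constant, as exchanges are involutions fixing constant tuples. Hence not all subsums with $k$ terms vanish modulo $w$, and there are sets $I,I'$ of $k$ large coordinates, differing in one element, with
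\[|s_I|_w<M=|s_{I'}|_w.\]
Choose a set $J$ of $k$ large coordinates disjoint from $I\cup I'$. If $|s_J|_w=M$, exchange $J$ with $I$, and otherwise exchange it with $I'$. Either way, we create a coordinate of absolute value greater than $M$, a contradiction.
\end{proof}

\section{Multipliers}\label{sec:mult}

For distinct indices $i,j,k,l$, let $\mu_{ij}^{kl}$ be the monomial map that multiplies $x_i$ by $x_k/x_l$ and divides $x_j$ by $x_k/x_l$. It does not preserve the sum of the coordinates, but we will see that it is a limit of words.

\begin{definition}
For a block $C$, let $\Lambda_C$ be the group of birational automorphisms of $\bbG_{\mathrm m}^C$ generated by the exchanges and the maps $\mu_{ij}^{kl}$ with all indices in $C$. The group of \emph{multipliers} $M_C\subset\bbQ(x_C)^\times$ is generated by the functions $(x_k/x_l)\circ\lambda$ for $k,l\in C$ and $\lambda\in\Lambda_C$.
\end{definition}

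The group $M_C$ is stable under $\Lambda_C$. If $f\in M_C$ and $i,j\notin C$, then the map
\begin{equation}\label{eq:shear}
(x_C,x_i,x_j)\mapsto(x_C,\,f(x_C)x_i,\,x_j/f(x_C))
\end{equation}
is a product of maps $\lambda^{-1}\mu_{ij}^{kl}\lambda$ with $k,l\in C$ and $\lambda\in\Lambda_C$.

\begin{lemma}\label{lem:lift}
Let $f\in M_C$, let $i,j,h,h'$ be distinct indices outside $C$ and put $t=1/(x_h+x_{h'})$. There is a word in $C\cup\{i,j,h,h'\}$ that preserves $x_h/x_{h'}$ and acts on $(t,x_C,x_i,x_j)$ by a rational map $\Phi_f$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $c$ has algebraically independent coordinates, then $\Phi_f$ is regular on a Zariski neighbourhood of $\{0\}\times\{c\}\times\bbA^2$. The word is defined at all tuples of units corresponding to points of this neighbourhood with $t\neq0$.
\item The map $\Phi_f$ preserves the locus $t=0$ and acts there by~\eqref{eq:shear}.
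\end{enumerate}
\end{lemma}

\begin{proof}
We first lift a single map $\mu_{ij}^{kl}$. Swap the ratios of the pairs $(h,h')$ and $(k,l)$, exchange $\{h,j\}$ with $\{h',i\}$, transpose $h$ and $h'$, and swap the ratios of $(h,h')$ and $(k,l)$ again. This restores $x_h/x_{h'}$. Put
\[q=x_k+x_l,\qquad\rho=\frac{x_k+tqx_j}{x_l+tqx_i}.\]
After the first swap, $(x_h,x_{h'})$ equals $(x_k,x_l)/(tq)$ in terms of the original coordinates. The effect of the whole word is therefore
\begin{align*}
(x_i,x_j)&\mapsto(\rho x_i,\;x_j/\rho),\\
(x_k,x_l)&\mapsto\frac{q}{\rho x_l+x_k/\rho}\,(\rho x_l,\;x_k/\rho),\\
t&\mapsto\frac{t}{1+t(x_i+x_j-\rho x_i-x_j/\rho)}.
\end{align*}
Near a point with $t=0$ and $x_kx_lq\neq0$, this map is regular for arbitrary $x_i,x_j$, and the sums in the exchanges are non-zero for $t\neq0$. At $t=0$ we have $\rho=x_k/x_l$, and the map is $\mu_{ij}^{kl}$.

Now write~\eqref{eq:shear} as a product of maps $\lambda^{-1}\mu_{ij}^{kl}\lambda$, write each $\lambda$ in terms of generators, and replace each monomial generator by its lift. At $t=0$, every step preserves the algebraic independence of the coordinates in $C$, so every step is regular at the relevant points.
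\end{proof}

Over a local field, for $x_C$ near $c$ and $x_i,x_j$ in a bounded set, the word therefore differs from~\eqref{eq:shear} by $O(|t|)$. It changes $x_h+x_{h'}$ by $O(1)$, since the total sum is preserved.

\begin{proposition}\label{prop:density}
Let $x_C$ be a general tuple and let $\Sigma'\subset\Sigma$. Let $A\subset C$ be a block with $|C|=2|A|+6$. Suppose that $A$ is unbounded at $w$ for each individual $w\in\Sigma'$. Then $\{f(x_C)\mid f\in M_C\}$ is dense in $L_{\Sigma'}^\times$.
\end{proposition}

\begin{proof}
Let $I,J$ be disjoint subsets of the same size of a block $C'$, and suppose that there is an index $l\in C'\setminus(I\cup J)$. Composing $x_k/x_l$, for $k\in I$, with the exchange of $I$ and $J$ shows that $s_J/s_I\in M_{C'}$.

Write $C=C'\sqcup A\sqcup J\sqcup\{j\}$, with $C'=\{1,\dots,5\}$ and $|J|=|A|$. Composing $(x_1+x_2)/(x_3+x_4)$ with powers of $\mu_{15}^{34}$ shows that $M_{C'}$ contains all the $f_k$. So the closure of the set of values of $M_{C'}$ is open in $L_\Sigma^\times$.

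Now let $f\in M_{C'}$, let $i\in A$ and let $g$ be a word in $A$. Apply $g$ and then~\eqref{eq:shear}. This changes $s_A/s_J$ into $(s_A+(f-1)(gx)_i)/s_J$. Dividing the second function by the first gives
\begin{equation}\label{eq:amplify}
1+(f-1)\frac{(gx)_i}{s_A}\in M_C.
\end{equation}
Fix $w\in\Sigma'$. There is a $\delta>0$ such that, for any $z\in L_w$ with $|z|_w<\delta$, the value of $f-1$ can be made to tend to $z$ at $w$ and to $0$ at the other places. On the other hand, $|(gx)_i/s_A|_w$ can be made arbitrarily large. By~\eqref{eq:amplify}, the closure of the set of values of $M_C$ contains the factor $L_w^\times$ of $L_\Sigma^\times$. This holds for every $w\in\Sigma'$.
\end{proof}

\section{Several places}\label{sec:several}

We will handle the places of $\Sigma$ one at a time. The following result prevents the number of coordinates in use from growing in the process. Put $m_3=2m_2+12$.

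\begin{proposition}\label{prop:seed}
For every non-empty $\Sigma'\subset\Sigma$, there is a non-empty open set $\cU_{\Sigma'}\subset(L_{\Sigma'}^\times)^{m_3}$ all of whose points are unbounded at $\Sigma'$.
\end{proposition}

\begin{proof}
Let $C$ be a block of size $2m_2+6$. Choose a general tuple $c$, indexed by $C$, with two coordinates that are separated at every place in $\Sigma'$. By Propositions~\ref{prop:one} and~\ref{prop:density}, the values of $M_C$ at $c$ are dense in $L_{\Sigma'}^\times$. We work over $L_{\Sigma'}$ from now on. Our tuples will be $(x_C,a,b,y,h_1,h_2,h_3)$. Put $s=h_1+h_2$ and $\sigma=h_1+h_2+h_3$, and let $\Pi$ be the product of all the coordinates.

Choose a compact set $O\subset(L_{\Sigma'}^\times)^2$ with non-empty interior, on which $a+b$ is invertible and $\theta=a/(a+b)$ has absolute value at least $3$ at every place. Choose a compact set $J\subset L_{\Sigma'}$ with non-empty interior that avoids $0$ and $1$ at every place and contains
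\[\frac{1-\theta}{\nu-\theta}\]
whenever $\theta$ comes from $O$ and $\|\nu\|\leq1/2$. Then
\[O'=\{(a+b)(\rho,1-\rho)\mid(a,b)\in O,\ \rho\in J\}\]
is a compact subset of $(L_{\Sigma'}^\times)^2$. By density and compactness, $O'$ is a finite union of compact sets, each of which is carried into the interior of $O$ by multiplication by $(f(c),f'(c))$ for some $f,f'\in M_C$. Apply Lemma~\ref{lem:lift} with the pair $(h_1,h_2)$, first to $(a,y)$ and then to $(b,y)$. We obtain constants $\delta,\lambda>0$ such that the following holds for all small $\eta>0$. If
\[(a,b)\in O',\qquad\|y\|\leq1,\qquad\|x_C-c\|\leq\delta,\qquad\|1/s\|\leq\eta,\]
then some word moves $(a,b)$ into $O$, fixes $h_1/h_2$ and $h_3$, changes $s$ by at most $\lambda$, and changes $x_C$ by at most $\lambda\|1/s\|$. We take $\delta$ small enough that $x_C$ stays in a compact set of units.

Consider the conditions
\begin{equation}\label{eq:region}
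\begin{gathered}
(a,b)\in O,\qquad h_1/s\in J,\qquad\|\sigma/s\|\leq\tfrac14,\qquad\|\Pi\|\leq1,\\
\|1/s\|\leq\eta,\qquad\|x_C-c\|\leq\delta-2\lambda\|1/s\|.
\end{gathered}
\end{equation}
They define a set with non-empty interior, and we take $\cU_{\Sigma'}$ to be this interior. They imply that each $|h_i/s|_w$ is bounded below. As $\|\Pi\|\leq1$, it follows that $\|y\|\leq1$ if $\eta$ is small. It now suffices to carry any tuple satisfying~\eqref{eq:region} to another such tuple, while at least doubling $|s|_w$ for every $w\in\Sigma'$.

First swap the ratios of $(h_1,h_2)$ and $(a,b)$. This makes $h_1/s=\theta$ and puts $(a,b)$ in $O'$. Next, return $(a,b)$ to $O$ by the word above. This replaces $s,\sigma$ by $s_1,\sigma_1$, changing each by at most $\lambda$. For small $\eta$, we have $|s_1|_w\geq\frac45|s|_w$, and $\nu=\sigma_1/s_1$ satisfies $\|\nu\|\leq1/2$. Finally, replace $(h_1,h_2,h_3)$ by $(h_2,h_3,h_1)$. The new values of $s$, $h_1/s$ and $\sigma/s$ are
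\[(\nu-\theta)s_1,\qquad\frac{1-\theta}{\nu-\theta},\qquad\frac{\nu}{\nu-\theta}.\]
Since $|\nu-\theta|_w\geq5/2$, the absolute value of $s$ has at least doubled at every place, and the first five conditions in~\eqref{eq:region} hold. So does the last, because $x_C$ has moved by at most $\lambda\|1/s\|$ and $\|1/s\|$ has at least halved.
\end{proof}

From now on, let $m\geq m_0=10(m_2+m_3)$ and let $S$ be disjoint from $S_\psi$. This value of $m_0$ leaves room for all the disjoint blocks chosen below.

\begin{lemma}\label{lem:separate}
Let $x\in X(K_S)$ and $w\in\Sigma$. Then there are indices $i\neq j$ and $\gamma\in\Gal(L/K)$ such that $\gamma(x_i)$ and $x_j$ are separated at $w$.
\end{lemma}

\begin{proof}
Suppose not. Then $w$ is not complex, and no two of the $n$ elements $\gamma(x_i)$ are separated at $w$. Denote their images in $L_w$ by $y_1,\dots,y_n$, so that $\psi=(\sum y_k)^n/\prod y_k$. If $w$ is finite then $y_k/y_1\equiv1$ for all $k$, whence $|\psi-n^n|_w<1$. If $w$ is real then the $y_k$ are positive, whence $\psi>n^n$ by the inequality of arithmetic and geometric means. In both cases $w$ lies above $S_\psi$, a contradiction.
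\end{proof}

\begin{proposition}\label{prop:several}
Let $x\in X(K_S)$ be general and let $\Sigma'\subset\Sigma$. Then a sequence of exchanges and conjugations carries $x$ to a point with four disjoint blocks of size $m_3$, each unbounded at $\Sigma'$.
\end{proposition}

\begin{proof}
The statement is vacuous for $\Sigma'=\emptyset$. Suppose that $x$ has four such blocks for $\Sigma'$, let $w\in\Sigma\setminus\Sigma'$ and put $\Sigma''=\Sigma'\cup\{w\}$. Take $i,j,\gamma$ as in Lemma~\ref{lem:separate} and replace $x_i$ by $\gamma(x_i)$. Two of the four blocks, say $A_1$ and $A_2$, contain neither $i$ nor $j$. All other indices will be chosen outside $A_1\cup A_2$.

We first produce two disjoint pairs that are separated at $w$. We may assume that $w$ is not complex. By Proposition~\ref{prop:one}, any block $B$ of size $m_2$ containing $i$ and $j$ is unbounded at $w$. If $w$ is real, it is unbounded in both directions because its sum is fixed. Choose five coordinates $e,a,a',b,b'$ outside $B$, with the last four of the same sign if $w$ is real. Exchanging $(z,e)$ with $(a,a')$, where $z$ is a coordinate in $B$, multiplies $a$ and $a'$ by $(z+e)/(a+a')$. By first applying a word in $B$, we can make this factor as large as we please, and negative if $w$ is real. Then $(a,b)$ and $(a',b')$ are separated. Enlarge these pairs to disjoint blocks $B_1,B_2$ of size $m_2$. Both are unbounded at $w$.

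Fix $h\in A_1$ and $h'\in B_1$. We claim that words in $A_1\cup B_1$ make $x_h+x_{h'}$ arbitrarily large at all places of $\Sigma''$ simultaneously. Given $M$, choose values $z_1,z_2$ of $x_{h'}$ on the $B_1$-orbit with $|z_1-z_2|_w>2M$. Then choose a value $z$ of $x_h$ on the $A_1$-orbit so large that $z+z_1$ and $z+z_2$ have absolute value greater than $M$ at all places of $\Sigma'$. One of them also has absolute value greater than $M$ at $w$, which proves the claim.

By Proposition~\ref{prop:density}, we can enlarge $A_2\cup B_2$ to a block $C$, disjoint from $A_1\cup B_1$, whose multipliers have dense values in $L_{\Sigma''}^\times$. Choose four new disjoint blocks of size $m_3$ and one more index $j'$. For each index $i'$ in the new blocks choose a multiplier, in such a way that multiplication by their values carries each new block into $\cU_{\Sigma''}$. Make $t=1/(x_h+x_{h'})$ sufficiently small at all places of $\Sigma''$; this affects only $A_1\cup B_1$. Applying the words of Lemma~\ref{lem:lift} for the pairs $(i',j')$ in turn now puts all four new blocks in $\cU_{\Sigma''}$. We conclude by Proposition~\ref{prop:seed}.
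\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
The closure of $X(K)$ is clearly contained in $\pi^{-1}(\overline{T(K)})$, and the latter set is open by Lemma~\ref{lem:T}. Let $U$ be a non-empty open subset of it. We must show that $U$ meets $X(K)$. Choose a general point $x\in U$. By Proposition~\ref{prop:several}, after shrinking $U$ and applying exchanges and conjugations, we may assume that $x$ has disjoint blocks $A_1,A_2$ of size $m_3$ that are unbounded at $\Sigma$.

Use Proposition~\ref{prop:density} to enlarge $A_2$ to a block $C$, disjoint from $A_1$, whose multipliers have dense values in $L_\Sigma^\times$. Choose $h\in A_1$ and two further indices $h',j$. After renumbering, we may assume that the indices $1,\dots,6$ have not been used.

Since $x_5\neq x_6$ at every place, a small change in $x_1$ can be compensated by small changes in $x_5$ and $x_6$, so as to keep the sum and product of the three fixed. Thus, for all $z$ in an open neighbourhood $U_1$ of $x_1$ in $L_\Sigma^\times$, there is a point $x(z)\in U$ with first coordinate $z$ that agrees with $x$ outside $\{1,5,6\}$. Choose $f\in M_C$ such that
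\[z_0=-x_2/f(x_C)\in U_1.\]
Apply to $x(z)$ a word in $A_1$ that makes $t=1/(x_h+x_{h'})$ small at all places of $\Sigma$, and then the word of Lemma~\ref{lem:lift} for $f$, with $i=1$. The first coordinate becomes $\phi(t,z)$, where $\phi$ is analytic near $(0,z_0)$ at each place, does not depend on the word in $A_1$, and satisfies $\phi(0,z)=f(x_C)z$. By the implicit function theorem, once $t$ is small enough there is a $z\in U_1$ near $z_0$ at which the words are defined and $\phi(t,z)=-x_2$.

The coordinates $x_2,x_3,x_4$ have not changed, so the resulting point lies in the closure of $X(K)$ by Lemma~\ref{lem:Z}. Undoing the words shows that $x(z)\in U$ does too.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:BM} and~\ref{cor:split}]
Let $X^c$ and $T^c$ be smooth projective compactifications of $X$ and $T$. Classes in $\Br(T^c)$ pull back to unramified classes on $X$, hence to $\Br(X^c)$, and there are finitely many of them modulo constants. A point of the Brauer--Manin set of $X^c$ can therefore be approximated by a point $(x_v)\in\prod_vX(K_v)$ such that $(\pi(x_v))$ lies in the Brauer--Manin set of $T^c$. Since $T$ is a torsor under a torus, a theorem of Sansuc~\cite[\S8]{Sansuc} states that $T(K)$ is dense in that set. Corollary~\ref{cor:BM} now follows from Theorem~\ref{thm:closure}.

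For Corollary~\ref{cor:split}, apply Theorem~\ref{thm:closure} and Lemma~\ref{lem:Z} with $L=K$ and $\psi=n^n-1$. The local points of a dense Zariski open subset of a smooth variety are dense, so the conclusion passes to every smooth projective model.
\end{proof}

\section{Kodaira dimension}\label{sec:kodaira}

We now let the field $L$ vary in a family of quadratic extensions. The set $S_\psi$ is insensitive to this twisting, whereas the canonical class of the total space is not.

\begin{proof}[Proof of Theorem~\ref{thm:kodaira}]
We use the standard fact that a rational form of top degree on a smooth projective complex variety is holomorphic if and only if it is square-integrable. Let $V_n$ be a smooth projective model of the hypersurface in Corollary~\ref{cor:split}. By Section~\ref{sec:geometry}, it carries the holomorphic form $\omega$ and is dominated by $D$. So it has dimension $n-2$, Kodaira dimension $0$ and geometric genus $1$. This settles the case $\kappa=0$.

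Let $\kappa\geq1$. Fix an odd $m\in\{m_0,m_0+1\}$, and put $n=2m$ and $\psi=n^n-1$. Let $e\geq\kappa+2$ and choose sufficiently general forms $f,g$ of degree $e$ on $\bbP^\kappa_\bbQ$, so that
\[\delta=f^2-\psi g^2\]
defines, over $\bbC$, two smooth hypersurfaces meeting transversally. Dehomogenise, and let $B\subset\bbA^\kappa$ be the open set where $\delta g\neq0$, with coordinates $t_1,\dots,t_\kappa$. Let $Y\to B$ be the \'etale double cover $y^2=\delta(t)$. Let $V^\circ\to B$ be defined by the equations~\eqref{eq:X}, with the trace and norm of $Y/B$. It is a smooth morphism with geometrically integral fibres. Let $V$ be a smooth projective compactification of $V^\circ$, so that $\dim V=\kappa+n-2$.

Let $K$ be any number field and let $t\in B(K)$. If $\delta(t)$ is a square in $K$, then the fibre $V^\circ_t$ is $X(K/K,n,\psi)$. Otherwise it is $X(L/K,m,\psi)$ with $L=K(\sqrt{\delta(t)})$. In that case the conic $T$ has the rational point $g(t)/(f(t)+\sqrt{\delta(t)})$, so $T(K)$ is dense in $T(K_S)$ for all finite $S$. In both cases $S_\psi=\emptyset$. By Lemma~\ref{lem:Z} and Theorem~\ref{thm:closure}, $V^\circ_t(K)$ is non-empty and dense in $V^\circ_t(K_S)$. Since $V^\circ(K_S)\to B(K_S)$ is open and $B(K)$ is dense in $B(K_S)$, every non-empty open subset of $V^\circ(K_S)$ meets such a fibre. Hence $V$ satisfies weak approximation over $K$.

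It remains to compute the invariants of $V$, which we do over $\bbC$. We have $V^\circ=(Y\times W)/\iota$, where $\iota$ changes the sign of $y$ and acts on $W$ by $m$ disjoint transpositions. So $V$ is dominated by $Y\times D$, which has the same dimension, and the Kodaira dimension of $V$ is at most $\kappa$. For each polynomial $h$ of degree at most $e-\kappa-1$, consider the form
\[h(t)\,\frac{dt_1\wedge\dots\wedge dt_\kappa}{y}\wedge\omega.\]
It is invariant under $\iota$, because $m$ is odd. It is square-integrable: $\omega$ is square-integrable, the zero locus of $\delta$ has normal crossings, and the bound on $\deg h$ excludes a pole at infinity. It therefore defines a holomorphic form on $V$. Hence the geometric genus of $V$ is at least $\binom{e-1}{\kappa}$, which tends to infinity with $e$. The ratios of these forms include $t_1,\dots,t_\kappa$, so the Kodaira dimension of $V$ is exactly $\kappa$.

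Finally, taking the product with $V_{n'}$ for $n'\geq m_0$ preserves weak approximation, the Kodaira dimension and the geometric genus, and raises the dimension by $n'-2$. The theorem follows with $c=2m+m_0-4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANP} E.~Ambrosi, R.~Newton and M.~Pagano, \emph{Wild Brauer classes via prismatic cohomology}, arXiv:2509.22025.

\bibitem{BGS} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 131--135.

\bibitem{BKT} J.~Bourgain, N.~Katz and T.~Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{BN} M.~Bright and R.~Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. \textbf{234} (2023), 819--891.

\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. \textbf{286} (2017), 579--602.

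\bibitem{Harari} D.~Harari, \emph{Weak approximation and non-abelian fundamental groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 467--484.

\bibitem{KNS} A.~Konstantinou, G.~Navone and H.~Spencer, \emph{On the $p$-adic density of rational points on split Kummer surfaces}, arXiv:2612.02165.

\bibitem{Pannekoek} R.~Pannekoek, \emph{Topological aspects of rational points on K3 surfaces}, Ph.D. thesis, Universiteit Leiden, 2013.

\bibitem{Sansuc} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981), 12--80.

\bibitem{Sarkozy} A.~S\'ark\"ozy, \emph{On sums and products of residues modulo $p$}, Acta Arith. \textbf{118} (2005), 403--409.

\bibitem{Shioda} T.~Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli \textbf{39} (1990), 211--240.

\bibitem{SD} P.~Swinnerton-Dyer, \emph{Density of rational points on certain surfaces}, Algebra Number Theory \textbf{7} (2013), 835--851.

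\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge Studies in Advanced Mathematics, vol.~105, Cambridge University Press, 2006.

\bibitem{Ulas} M.~Ulas, \emph{On some Diophantine systems involving symmetric polynomials}, arXiv:1305.6237.

\end{thebibliography}

\end{document}
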